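\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem*{aldous}{Aldous's Theorem}
\newtheorem*{croydon}{Croydon's Theorem}
\newtheorem*{hyp}{Hypothesis $\mathrm H(t_*)$}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\VV}{\mathbb V}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\NN}{\mathbb N}
\newcommand{\bN}{\mathbf N}
\newcommand{\dd}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\Gb}{\bar G}
\newcommand{\sG}{\mathsf G}
\newcommand{\sGb}{\bar{\mathsf G}}
\newcommand{\sB}{\mathsf B}
\newcommand{\sBb}{\bar{\mathsf B}}
\newcommand{\sF}{\mathsf F}
\newcommand{\cE}{\mathcal E}
\newcommand{\mm}{\mathfrak m}
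\newcommand{\MM}{\mathfrak M}
\newcommand{\DD}{\mathfrak D}
\newcommand{\hh}{\mathfrak h}
\newcommand{\pp}{\mathsf p}
\newcommand{\qq}{\mathsf q}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\iip}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title[Critical epidemics in dimension 6]{Duration, Scaling Limit and Resistance of Critical Spatial Epidemics in Dimension 6}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the critical spatial \emph{SIR} epidemic in dimension six, with village size or infection range large but fixed. The probability that it lasts $k$ generations is shown to be asymptotic to a constant times $k^{-1}(\log k)^{5/14}$. On this event the recovered set, rescaled with explicit logarithmic factors, converges to the occupation process of super-Brownian motion. A critical percolation cluster with at least $m$ vertices converges to the Brownian tree both in the graph metric, on the scale $m^{1/2}(\log m)^{1/14}$, and in the resistance metric, on the scale $m^{1/2}(\log m)^{1/21}$. This gives the scaling limit of random walk on the cluster, with a logarithmic correction to Alexander--Orbach scaling. The proofs rest on a replacement principle for the contacts between distinct clusters.
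\end{abstract}

\maketitle

\section{Introduction}

\subsection{Spatial \emph{SIR} epidemics}
A critical epidemic resembles a branching random walk as long as it seldom runs into its own past. For populations made of villages of size $N$ in dimensions $d\le3$, Lalley \cite{L} and Lalley and Zheng \cite{LZ} showed that the resemblance ends after about $N^{2/(6-d)}$ generations, and they identified the limit process on that scale. The limit process is studied in \cite{LPZ}, and Hong \cite{Hong} has related limit theorems for $d\ge4$. In these works the number of neighbors of an individual tends to infinity. They leave open the long-time behavior in a fixed population, and the exponent $2/(6-d)$ marks six as the borderline dimension. In this article we determine the long-time behavior in that dimension.

Fix integers $N,L\ge1$, and put
\[
 \VV=L^{-1}\mathbb Z^6\times\mathbb Z/N\mathbb Z,\qquad n=NL^6 .
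\]
The points of $\VV$ are the individuals. In expressions such as $|x|$ and $x/r$ we identify $x$ with its position in $\mathbb R^6$. Distinct points $x,y$ are \emph{neighbors} if $|x-y|\le1$. Each infected individual infects each susceptible neighbor independently with probability $p$, and is immune from the next generation on. Let $X_j$ be the infected set in generation $j$, with $X_0=\{0\}$. The case $L=1$ is the model of \cite{LZ}, and the case $N=1$ is the spread-out model on $\mathbb Z^6$.

\subsection{Epidemics and percolation}
Perform bond percolation with parameter $p$ on $\VV$, and let $K$ be the cluster of $0$. Write $\dd_1$ for the graph distance in the open subgraph, and $\dd_2$ for the effective resistance when open edges are unit resistors. The epidemic can be realized as $X_j=\{x:\dd_1(0,x)=j\}$. It is \emph{critical} when $p$ is the percolation threshold $p_c$.

Above dimension six the lace expansion \cite{HS} applies to spread-out models. There the survival probability is of order $1/k$ and the Alexander--Orbach conjecture holds \cite{KN}. Scaling limits of large high-dimensional clusters have been obtained in \cite{BH,CCFK}. In dimension six, physicists predict logarithmic corrections. Those for cluster sizes go back to Essam, Gaunt and Guttmann \cite{EGG}, and those for epidemics and resistances to Janssen and Stenull \cite{JS,SJ}. The closest rigorous work in the literature is that of Hutchcroft \cite{H1,H3}. He determined the logarithmic corrections to cluster sizes for hierarchical and long-range percolation at their critical dimensions, and the limit of the long-range cluster as a measure. Those models have different exponents, and the limit does not record the internal metric of the cluster. For the spatial one-arm probability of six-dimensional loop soups, see \cite{Gao}.

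\subsection{The Brownian tree}
A \emph{spatial space} is a compact metric space with a root, a finite measure, and a continuous map into $\mathbb R^6$. Two such spaces are $\eta$-close if they embed isometrically in one metric space in such a way that the roots are within $\eta$, the measures are within $\eta$ in Prokhorov distance, and each point of either space is within $\eta$ of a point of the other whose image is within $\eta$ of its own. This defines the \emph{spatial Gromov--Hausdorff--Prokhorov topology}.

Let $\mathcal T_1$ be the tree coded by twice a standard Brownian excursion, mapped into $\mathbb R^6$ by tree-indexed Brownian motion with generator $\Delta$. Obtain $\mathcal T_v$ from it by multiplying mass by $v$, distances by $v^{1/2}$ and positions by $v^{1/4}$. Set
\[
 \NN=\int_0^\infty \PP(\mathcal T_v\in\cdot)\,\frac{dv}{\sqrt{2\pi v^3}} .
\]

\begin{aldous}[\cite{A}]
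The subtree of $\mathcal T_1$ spanned by the root and $j$ independent random points is binary. On each labeled shape, its $2j-1$ edge lengths have density $\Sigma e^{-\Sigma^2/2}$, where $\Sigma$ is their sum.
\end{aldous}

By scaling and integration over $v$, the corresponding density under $v^je^{-v/2}\NN$ is $e^{-\Sigma}$. We also use two standard facts \cite{LG}. First, $\NN(\text{height}\ge h)=2/h$. Second, the image of the mass measure under (distance to the root, position) is $ds\,\mathcal X_s(dx)$, where the law of $\mathcal X$ under $\NN$ is the canonical measure of super-Brownian motion with generator $\Delta$ and branching rate one.

\subsection{Scaling limit of the critical epidemic}

\begin{thm}\label{thm:sir}
There is $n_0$ such that, whenever $NL^6\ge n_0$ and $p=p_c$, the following hold with constants $b_0,b_1,b_2\in(0,\infty)$ depending on $N,L$.
\begin{itemize}
\item[(i)] As $k\to\infty$,
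\[
 \PP(X_k\ne\emptyset)\sim b_0\,\frac{(\log k)^{5/14}}{k}.
\]
\item[(ii)] Let $r_k=b_2k^{1/2}(\log k)^{1/12}$. Conditionally on $X_k\neq\emptyset$,
\[
 \Bigl(\frac{(\log k)^{1/7}}{b_1k^2}\sum_{j\le ks}\sum_{x\in X_j}\delta_{x/r_k}\Bigr)_{s\ge0}
 \Longrightarrow\Bigl(\int_0^s\mathcal X_u\,du\Bigr)_{s\ge0}
\]
in $D([0,\infty);M_F(\mathbb R^6))$, where $\mathcal X$ has law $\NN(\cdot\mid\mathcal X_1\ne0)$. The duration of the epidemic divided by $k$ converges jointly to the extinction time of $\mathcal X$.
\end{itemize}
\end{thm}

\begin{remark}
For branching random walk the same statements hold without logarithms. We need $NL^6$ large, so the case $N=L=1$ is not covered. Part (ii) describes the infected set after summation over generations; we make no claim about the size of a single generation.
\end{remark}

\subsection{Geometry of a large outbreak}

\begin{thm}\label{thm:tree}
Under the same hypotheses there are $a_0,a_1,a_2\in(0,\infty)$ such that the following holds. Condition on $|K|\ge m$, root $K$ at $0$, give each point mass $1/m$, and divide positions by $a_0m^{1/4}(\log m)^{5/42}$. With either of the metrics
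\[
 \frac{\dd_1}{a_1m^{1/2}(\log m)^{1/14}},\qquad \frac{\dd_2}{a_2m^{1/2}(\log m)^{1/21}},
\]
$K$ converges in law to $\NN(\cdot\mid v\ge1)$ in the spatial Gromov--Hausdorff--Prokhorov topology as $m\to\infty$. The maximal difference between the two rescaled metrics tends to $0$ in probability.
\end{thm}

Both theorems are proved in \S\ref{sec:dyn}. The convergence of resistances has a consequence for random walk, through the following result.

\begin{croydon}[\cite{Cr}, \S7]
Suppose that random spatial spaces converge in law, and that they and their limit carry resistance metrics and measures of full support. Then the annealed laws of the images in $\mathbb R^6$ of the associated Markov processes, started at the roots, converge in the Skorokhod topology.
\end{croydon}

\begin{cor}\label{cor:walk}
In the setting of Theorem~\ref{thm:tree}, let $S$ be the walk from $0$ that crosses each open edge at rate one. Then the process
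\[
 s\longmapsto \frac{S\bigl(s\,a_2m^{3/2}(\log m)^{1/21}\bigr)}{a_0m^{1/4}(\log m)^{5/42}}
\]
converges in law to the image of Brownian motion on the limiting tree.
\end{cor}

\begin{remark}
Thus the time scale $s$ of the walk corresponds to the distance $s^{1/6}(\log s)^{1/9}$. The exponents $1/14$ and $1/21$ in Theorem~\ref{thm:tree} require more than the asymptotics of cluster sizes. Cycles occur on all scales, and the two metrics react to them through different rules for combining parallel paths; see Proposition~\ref{prop:Y}.
\end{remark}

\begin{remark}
The running parameters and one-loop diagrams below are those of the field-theoretic calculations \cite{EGG,JS,SJ}. Following cluster moments to second order along a differential equation is the method of \cite{H1,H3}. Inductions on the percolation parameter are used in high dimensions in \cite{BR,DMPS}. Proposition~\ref{prop:rep} plays the role of the replacement lemma in hydrodynamic limits \cite{GPV}. Other borrowed arguments are credited where they occur.
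\end{remark}

\subsection{Notational conventions}
We write $C$ for large constants and $c$ for small positive exponents, which need not be the same at each occurrence. A dot denotes $\partial_t$, and $\ip x=|x|\vee1$. For a function $k$ on $\VV$ and finite sets $A,B$, put $k(A,B)=\sum_{a\in A,b\in B}k(a-b)$. The event that the sets $I$ and $I'$ are each connected, and lie in different clusters, is written $I|I'$. A set of points is \emph{$\ell$-separated} if all its distances are at least $\ell$. We use freely the BK inequality, Russo's formula, the tree-graph inequality and the sharpness of the phase transition; see \cite{AN,G}.

\section{Connection probabilities in $d=6$}\label{sec:stat}

This section supplies the estimates on subcritical clusters that the study of lengths requires.

\subsection{Running parameters}
Let $\Omega\asymp n$ be the number of neighbors of $0$, and let $J$ be the uniform distribution on them. Give the edges independent exponential opening times of rate $1/\Omega$. At time $t$ this is percolation with $p=1-e^{-t/\Omega}$; let $t_c$ correspond to $p_c$. Write $K_t(x)$ for the cluster of $x$, $K_t=K_t(0)$, $\tau_t(I)$ for the probability that $I$ is connected, and $\tau_t(x)=\tau_t(\{0,x\})$. For $t<t_c$ define, omitting the subscript $t$,
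\begin{gather*}
 \chi=\EE|K|,\qquad \xi^2=\frac1{12\chi}\sum_x|x|^2\tau(x),\qquad
 \lambda=\frac{\dot\chi}{\chi^2},\qquad V=\frac{\EE|K|^2}{\chi^3},\qquad Z=\frac\chi{\xi^2},\\
 M=V\chi^2,\qquad g=\frac{V^2Z^3}{128\pi^3n},\qquad \theta=\log\chi,\qquad \eps=\frac1{n+\theta},\qquad W=\log^2(1/\eps),\\
 T_i=\frac1\chi\sum_x\EE[\dd_i(0,x);0\lr x],\qquad Y_i=T_i/\chi\qquad(i=1,2).
\end{gather*}
We have $\lambda,V\le1$, and $\theta\uparrow\infty$ as $t\uparrow t_c$. Russo's formula reads $\dot\tau(b)=\EE[J(K(0),K(b));0\nlr b]$. We wish to replace $J$ here by a multiple of a kernel of long range, and we measure the error by
\[
 \|k\|_t=\chi^{-2}\sum_b\EE\bigl[\,|k(K_t(0),K_t(b))|\,;\,0\nlr b\bigr].
\]

Let $h_l$ be the heat kernel of $\Delta$ on $\mathbb R^6$, and $\mathcal G=\int_0^\infty e^{-l}h_l\,dl$. For a function $\varphi$ of the pair of lengths $\mathbf d=(\dd_1,\dd_2)$, put
\[
 \tau^\varphi(x)=\EE[\varphi(\mathbf d(0,x));0\lr x],\qquad
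 G^\varphi(x)=\frac{\chi\one_{|x|\ge1}}{n\xi^6}\int_0^\infty\varphi(lT_1,lT_2)e^{-l}h_l(x/\xi)\,dl .
\]
For $\varphi\equiv1$ write $G$. Our majorant is
\[
 \Gb^{(a)}(x)=\one_{x=0}+Zn^{-1}\ip x^{-4}\exp\bigl(-a\sqrt{|x|/\xi}\bigr).
\]
Without a superscript, $\Gb$ means $\Gb^{(a)}$ for a constant $a\in(0,1]$ that may decrease in the course of an argument. Set $t_0=1-n^{-1/2}$ and $\theta_1=(\log n)^5$. The constants $A_*,B_*,\kappa$ below are chosen in \S\ref{ssec:flow}.

\begin{hyp}
For every $t\in[t_0,t_*]$:
\begin{itemize}
\item[(H1)] $\tau\le A_*\Gb^{(1)}$.
\item[(H2)] The numbers $\lambda(n\eps)^{-2/7}$, $V(n\eps)^{-4/7}$ and $Z(n\eps)^{1/21}$ lie in $[1/A_*,A_*]$. If $t_0\le r\le t$ and $\theta_t-\theta_r\le1$, the logarithms of $\lambda,V,Z$ change by at most $\eps^{1/3}$ between $r$ and $t$.
\item[(H3)] There are $z_t$ and $\rho_t$ with $|z_t/\lambda-1|\le\eps^{1/3}$ and $\|J-z_t\rho_t\|_t\le\eps^{100}$. If $\theta\le\theta_1$ then $(z_t,\rho_t)=(1,J)$. Otherwise $\rho_t$ is the uniform distribution on a ball $\{|x|\le\ell\}$ with $\xi e^{-B_*W}\le\ell\le\xi e^{-W}$.
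\item[(H4)] If $\theta\ge\theta_1/4$ and $|x|\ge\xi e^{-W^2}$, then $|\tau(x)-G(x)|\le\eps^\kappa Zn^{-1}|x|^{-4}$.
\end{itemize}
\end{hyp}

\begin{prop}\label{prop:stat}
If $n$ is large, $\mathrm H(t_*)$ holds for all $t_*\in[t_0,t_c)$. As $t\uparrow t_c$, we have $g=2/(7\theta)+O(\theta^{-1-c})$, and $\lambda\theta^{2/7}$, $V\theta^{4/7}$, $Z\theta^{-1/21}$ have finite positive limits.
\end{prop}

In the rest of this section we assume $\mathrm H(t_*)$ and take $t_0\le t\le t_*$. Then $g\asymp\eps$, $V\asymp\lambda^2$ and $\lambda\ge\eps^{2/7}/C$. All assertions are made for $\eps$ sufficiently small. Only finitely many are needed for Proposition~\ref{prop:stat}, so for that purpose it suffices to take $n$ large. Exponents of $\eps$ never depend on $A_*$, $B_*$, or the constants $B$ of the next paragraph.

A length $\ell\le\xi$ is \emph{mesoscopic} if $\ell\ge\xi e^{-BW}$ for a constant $B$. A time $s\le t$ is \emph{mesoscopic} if $\theta_t-\theta_s\le BW$. Over such times $\lambda,V,Z,\eps,W$ change by factors $1+O(\eps^c)$. For mesoscopic lengths, $R\ll\ell$ means that $R\le\xi e^{-BW}$ with $B$ sufficiently large in terms of the constants already chosen. The ordinary tree-graph bounds lose a factor $\eps^{-C}$, and this loss is harmless whenever a power of $R/\ell$ is gained.

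\subsection{Estimates on kernels and cluster sizes}
The six lemmas of this subsection are proved in the Appendix.

\begin{lemma}\label{lem:kernel}
We have $\sum\Gb\le C\chi$ and
\begin{align}
 \Gb^{(a)}(x)\Gb^{(a)}(y)&\le C\Gb^{(a)}(x+y)\bigl[\Gb^{(a/2)}(x)+\Gb^{(a/2)}(y)\bigr],\label{eq:3G}\\
 \Gb^{(a)}*\Gb^{(a)}(x)&\le C\chi\,(1\wedge\ip x^2/\xi^2)\,\Gb^{(a)}(x),\label{eq:conv}\\
 \Gb^{*3}(x)&\le\one_{x=0}+CZ^3n^{-1}\log(2+\xi/\ip x).\label{eq:triple}
\end{align}
\end{lemma}

Edges of abstract trees are called \emph{lines}.

\begin{lemma}\label{lem:near}
Let $1\le R\le\ell\le\xi$. Take a tree with $j$ lines and $i$ free vertices, whose other vertices are pinned at a nonempty $\ell$-separated set of diameter $r$. Sum the product of $\Gb$ over the lines, over all positions in which some free vertex is within $R$ of another vertex. The result is at most
\[
 \eps^{-C}(\xi/\ell)^{4j}(R/\xi)\,\xi^{6i-4j}\exp\bigl(-\sqrt{r/\xi}/C\bigr).
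\]
\end{lemma}

A cluster at time $s$ is \emph{tame} if it has at most $\eps^{-2}\chi_s^2$ points, Euclidean diameter at most $\eps^{-5}\xi_s$, and no open self-avoiding path longer than $\eps^{-2}\chi_s$. Otherwise it is \emph{wild}. We write $\iota$ for any quantity bounded by $\exp(-\eps^{-2}/C)$. It is smaller than every power of $1/(n\chi)$.

\begin{lemma}\label{lem:tame}
For each $j$ and each mesoscopic $s$, $\EE[|K_s|^j;K_s\text{ wild}]\le\iota$. The same holds in every subgraph.
\end{lemma}

The next comparison is in the spirit of Newman \cite{N}; its entropy form comes from \cite{DM,H2}.

\begin{lemma}\label{lem:hell}
Let $t_0\le r\le t'\le2$ and $1\le v\le\infty$. Explore the cluster of $0$ one point at a time, revealing all edges at that point, until it is exhausted or $\lceil v\rceil$ points have been treated. The laws of the exploration at times $r$ and $t'$ have squared Hellinger distance at most $C(t'-r)^2\EE[|K_r|\wedge v]$. Consequently
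\begin{equation}\label{eq:trunc}
 \EE[|K_t|\wedge v]\le C\sqrt{v/V}\qquad(v\ge M_{t_0}).
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:start}
$\mathrm H(t_0)$ holds if $A_*$ exceeds an absolute constant. Let $\varsigma=\frac1{12}\sum|x|^2J(x)$. If $\theta\le2\theta_1$, then $\lambda$, $V$ and $\varsigma Z$ are $1+O(n^{-2/5})$, and
\[
 1-\lambda\le C\theta_1/n,\qquad 0\le\tau*J*\tau-\dot\tau\le C\theta_1n^{-1}\,\Gb*\Gb .
\]
\end{lemma}

\begin{lemma}\label{lem:two}
Suppose that for each $t\in[t_0,t_*]$ there is $\rho$, equal to $J$ or uniform on a ball of radius at most $\eps\xi$, such that for $\ip x\ge\eps\xi$
\begin{equation}\label{eq:ode}
 |\dot\tau/\lambda-\tau*\rho*\tau|\le\eps^{1/4}\,\Gb*\Gb,\qquad \dot\tau/\lambda\le C\,\Gb^{(1)}*\Gb^{(1)} .
\end{equation}
Then, with absolute constants $C_0$ and $\kappa>0$, we have $\tau\le C_0\max_{t_0\le r\le t}(Z_r/Z_t)\,\Gb^{(1)}$, and
\[
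 |\tau(x)-G(x)|\le\eps^{2\kappa}Zn^{-1}|x|^{-4}\qquad\text{if }\theta\ge\theta_1/8,\quad |x|\ge\tfrac12\xi e^{-W^2}.
\]
\end{lemma}

A \emph{binary forest} $\sF$ has internal vertices of degree three, and leaves placed at given points. Its diagram $\sG(\sF)$ has a factor $V$ for each internal vertex and a factor $G$ for each line, and is summed over the positions of the internal vertices. Define $\sGb(\sF)$ in the same way from $\Gb$. A set $I$ of two or three points has a unique binary tree, also denoted $I$. The \emph{bridged trees} of $(I;y,b)$ arise by joining the midpoint of a line of $I$ to the midpoint of the line $yb$. Let $\sB$ and $\sBb$ be the sums of $\sG$ and $\sGb$ over them. We shall need the precise size of the deficit
\[
 \DD(I;y,b)=\tau(I)\tau(b-y)-\PP(I|yb).
\]
Conditioning on the cluster of $I$ gives the usual bound
\begin{equation}\label{eq:crude}
 0\le\DD\le\sum_w\tau(I\cup\{w\})\tau(w-y)\tau(b-w)\le CV^{-|I|}\sBb .
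\end{equation}

From now through \S\ref{ssec:rep} let $\theta\ge\theta_1/2$. Leaves are $\ell$-separated with $\ell$ mesoscopic, and we choose an auxiliary length $R\ll\ell$ and a time $s$ with $\xi_s\ll R$. A quantity attached to $j$ leaves is \emph{negligible} if these choices can make it smaller than $e^{-BW}\xi^{-2j}$ for any prescribed $B$. A diagram $\sGb$ of a tree with $j$ leaves of diameter $r$ lies between the two bounds $e^{\mp CW}\xi^{-2j}\exp(-C^{\pm1}a\sqrt{r/\xi})$. Taking a geometric mean gives the following rule. \emph{A negligible quantity that is at most $\eps^{-C}$ times a product of diagrams $\sGb$ is at most $\eps$ times that product, with a smaller $a$.} Errors $\iota$ due to wild clusters are absorbed in the same way, and we shall often omit them.

We shall also sum over leaves, two of which are tied by a uniform kernel of mesoscopic radius. Such a kernel is at most $e^{CW}\xi^{-2}\Gb$. So Lemma~\ref{lem:near} allows us to discard the positions that are not $\ell$-separated, for a sufficiently small mesoscopic $\ell$.

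\subsection{Blocks and upper bounds}
Clusters at time $s$ are called \emph{blocks}. In the \emph{block graph}, two blocks are adjacent if an edge open at time $t$ joins them. Write $\delta=t-s$, $z=z_s$, $\rho=\rho_s$ and $k_s=J-z\rho$. Since $\partial_t(1/\chi)=-\lambda$,
\begin{equation}\label{eq:delta}
 \delta z\chi_s=1+O(\eps^c),\qquad\delta\chi_s\le\eps^{-1/3}\qquad\text{if }\theta_t-\theta_s\ge W.
\end{equation}
Given that certain sets are blocks, the edges leaving them are independently open with probability at most $\delta/\Omega$, and the edges off them carry ordinary percolation. For mutually nonadjacent sets, the events of being a block are independent.

Let $\Phi(A,y)$ be the probability that $A\lr y$ given that $A$ is a block. Let $\Phi(A,A')$ be the probability that $A\lr A'$ given that both are blocks. Clearly
\begin{equation}\label{eq:U}
 \Phi(A,y)\le\sum_{a\in A}U(y-a),\qquad U=\one_{\{0\}}+\delta J*\tau_t .
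\end{equation}
This loses a factor $1/\lambda$. To recover it, define
\[
 e(A)=\EE\sum_B|k_s(A,B)|\,|B|,\qquad \mm(A)=\frac{|A|}{\chi_s},\qquad \psi(A)=\mm(A)+\frac{e(A)}{\eps_s^2\chi_s^2},
\]
where $B$ runs over the blocks of the graph with $A$ deleted. We have $e(A)\le3\chi_s|A|$ and $\EE e(K_s)=\chi_s^2\|k_s\|_s$. Therefore
\begin{equation}\label{eq:psi}
 \psi\le4\eps^{-2}\mm,\qquad \EE(\psi-\mm)(K_s)\le\eps^{97},\qquad
 \EE\bigl[\psi(K_s)^3/|K_s|\bigr]=V(1+O(\eps^c)).
\end{equation}

\begin{lemma}\label{lem:attach}
For every finite $A$ and every $v\le\infty$,
\begin{equation}\label{eq:vol}
 \EE\bigl[|K_t(A)\setminus A|\wedge v\bigm|A\text{ is a block}\bigr]\le C\psi(A)\bigl(\chi_s+\EE[|K_t|\wedge v]\bigr).
\end{equation}
Put $G^+=G+\eps^c\Gb$. If $A\ni a$ and $A'\ni y$ are tame and $|y-a|\ge R$, then
\begin{equation}\label{eq:Phi}
 \Phi(A,y)\le\psi(A)G^+(y-a),\qquad\Phi(A,A')\le\psi(A)\psi(A')G^+(y-a).
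\end{equation}
\end{lemma}

\begin{proof}
Let $f$ be an increasing subadditive set function with $f(\emptyset)=0$, and let $F(u)=\EE f(K_t(u))$. The conditional mean of $f(K_t(A)\setminus A)$ is at most $\delta\,\EE\sum_BJ(A,B)f(K_t(B))$, computed with $A$ deleted. Use $J(A,B)\le z\rho(A,B)+|k_s(A,B)|$. In the first term restore $A$, and in the second condition on $B$. This gives the bound
\[
 \delta z\sum_{a\in A}\rho*F(a)+\delta\,\EE\sum_B|k_s(A,B)|\sum_{b\in B}\bigl\{f(\{b\})+\delta J*F(b)\bigr\}.
\]
The choice $f=|\cdot|\wedge v$ gives \eqref{eq:vol}.

Next take $f=\one_{y\in\cdot}$. By (H1) and (H4), $|\tau-G|\le\eps^c\Gb$ beyond any mesoscopic distance, and shifts of size $\eps^{-C}\xi_s$ change $G$ by at most $\eps\Gb$ beyond distance $R/2$. So the first term is at most $\mm(A)G^+$. Tame blocks $B$ contribute at most $C\delta^2e(A)\Gb\le\eps(\psi-\mm)(A)\Gb$ to the second.

Finally, delete $A'$ and let $f$ be the indicator of having an open edge to $A'$. Then $F(u)=\Phi(A',u)$, which has just been bounded. The deletion does not affect the law of the tame blocks near $A$, so the same calculation applies.
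\end{proof}

Suppose a binary tree is realized in the block graph with tame blocks $D_v$ at its internal vertices, at distance at least $R$ from each other and from the leaves. Call this a \emph{regular realization}. Given these blocks, BK bounds its probability by a product of factors $\Phi$. By \eqref{eq:Phi} and \eqref{eq:psi},
\begin{equation}\label{eq:blocksum}
 \sum_{(D_v)}\ \prod_v\PP(D_v\text{ is a block})\prod_{\text{lines}}\Phi\ \le\ \sG+\eps^c\sGb .
\end{equation}
The same holds if different lines use different times, all mesoscopic and fixed before $s$. A leaf that is a given tame block $A$ contributes an extra factor $\psi(A)$.

\begin{prop}\label{prop:upper}
For $\ell$-separated $I$, $\tau(I)\le\sum_\sF(\sG(\sF)+\eps^c\sGb(\sF))$, summed over binary trees with leaves $I$.
\end{prop}

\begin{proof}
Choose a minimal subtree of the block graph joining the blocks of $I$. Regular realizations are covered by \eqref{eq:blocksum}. In any other case, join up the tree inside each block to obtain an open tree in $\VV$. Unless some block is wild, one of its branch points is within $2R$ of another branch point or of a leaf, where vertices of higher degree count as coinciding branch points. This is negligible by BK and Lemma~\ref{lem:near}.
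\end{proof}

\subsection{Blocking of one cluster by others}
A \emph{test function} is a map $\varphi:[0,\infty)^2\to[0,1]$ with Lipschitz constant at most $1/(\eps\chi)$. Let $I_1,\dots,I_j$ be sets of two or three points, and let $t_1,\dots,t_j\le t$ be mesoscopic times. Suppose that these points together with $y,b$ are $\ell$-separated. Let $X$ be the indicator that each $I_i$ is connected at time $t_i$ and that the sets lie in different clusters at time $t$. Let $S$ be the union of those clusters. Write $\beta^\varphi(S)$ for the amount by which $\tau^\varphi(b-y)$ decreases when the set $S$ is deleted from the graph, and put
\[
 \hh=\sum_D\Phi(D,y)\Phi(D,b),
\]
summed over the tame blocks $D\subset S$ at distance at least $R$ from $y$ and $b$.

\begin{prop}\label{prop:block}
Let $\varphi$ be a test function.
\begin{itemize}
\item[(a)] $\EE[X(\beta^\varphi(S)-\hh)_+]$ is negligible.
\item[(b)] If $j=1$ and $t_1=t$, then $\EE[X\hh]\le\sB+\eps^c\sBb$.
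\item[(c)] $\EE[X|\beta^\varphi(S)|]\le\eps^{9/10}\Gb(b-y)\prod_i\sGb_{t_i}(I_i)$. If $\theta\le2\theta_1$, this holds whenever the points are distinct.
\end{itemize}
\end{prop}

\begin{proof}
(a) Explore $S$ block by block. At step $i$, choose a point $u_i$ known to lie in $S$ but outside the explored set $S_{i-1}$. Reveal $D_i=K_s(u_i)$ and the opening times of all edges meeting it. Let $\mathcal F_i$ be the resulting filtration, and $\Delta_i=\beta^\varphi(S_i)-\beta^\varphi(S_{i-1})$.

The edges off $S_i$ are independent of $\mathcal F_i$. Hence $\EE[\Delta_i|\mathcal F_{i-1}]$ is the mean decrease of $\varphi(\mathbf d(y,b))\one_{y\lr b}$, in the graph without $S_{i-1}$, caused by deleting the block of $u_i$ \emph{in that same configuration}. There is no change unless an open self-avoiding path from $y$ to $b$ meets the block. By BK,
\[
 \EE[\Delta_i|\mathcal F_{i-1}]\le\EE[H_i|\mathcal F_{i-1}],\qquad H_i=\Phi(D_i,y)\Phi(D_i,b).
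\]
Also $|\Delta_i|\le\sum_{w\in D_i}\tau(w-y)\tau(b-w)$. By Lemma~\ref{lem:near}, the steps with $u_i$ within $2R$ of $y$ or $b$ contribute negligibly. For the other steps, if $D_i$ is tame, \eqref{eq:U} gives
\[
 |\Delta_i|+H_i\le Q_i:=\eps^{-C}\sum_{w\in D_i}\Gb(w-y)\Gb(b-w)\le Q:=\eps^{-C'}\xi_s^4R^{-8}.
\]
Put $\eta=\xi_s/\xi$. Let $\zeta_i=\Delta_i-H_i-\eta Q_i$ for these steps and $\zeta_i=0$ for all others. From $e^x\le1+x+x^2$ for $|x|\le1$ and $\zeta_i^2\le4QQ_i$ we get $\EE[\exp(\eta\zeta_i/4Q)|\mathcal F_{i-1}]\le1+\iota$. Except with probability $\iota$, there are at most $C\eps^{-2}\chi^2$ steps, and therefore $\sum\zeta_i\le4Q/(\eta\eps^2)$. Both $\EE[X]\,Q/(\eta\eps^2)$ and $\eta\,\EE[X\sum Q_i]$ are negligible, by the tree-graph inequality and $\xi_s\ll R$.

(b) More generally, let $D$ lie in the cluster of $I_i$. In the block graph, join $I_i$ by a minimal tree open at time $t_i$, and join $D$ to this tree by a path. With the two factors $\Phi$ in $\hh$, this is a bridged tree having $D$ as an internal vertex. For regular realizations use \eqref{eq:blocksum}; by BK, each other set $I_{i'}$ contributes a factor at most $\tau_{t_{i'}}(I_{i'})$. The remaining realizations are negligible as in Proposition~\ref{prop:upper}, by the bound $H_i\le Q_i$. The case $j=1$ is (b).

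(c) In the bound just obtained, apply \eqref{eq:3G} to the two subdivided lines and sum over their midpoints. This leaves the diagram of $I_i$ and the line $yb$, multiplied by terms $CV^2\Gb^{*3}(u-u')$, where $u$ is a vertex of $I_i$ and $u'\in\{y,b\}$. Since $|u-u'|\ge R$, each is at most $C\eps W$ by \eqref{eq:triple}. Proposition~\ref{prop:upper} bounds the other factors. This controls the positive part of $\beta^\varphi$, and $-\beta^\varphi\le\beta^{1-\varphi}$ controls the negative part.

If $\theta\le2\theta_1$ then $V\asymp1$, and we can start from the bound in \eqref{eq:crude} instead. Now \eqref{eq:triple} gives $C\theta_1/n$ unless $u=u'$. That can happen only for the internal vertex of $I_i$, and fixing its position costs a factor $C/n$.
\end{proof}

\subsection{Lower bounds}
For a binary forest $\sF$, let $\cE(\sF)$ be the following event. For each internal vertex $v$ and each line $l$ at $v$ there is an edge $a_{vl}u_{vl}$ that opened in $(s,t]$, and after these edges are deleted:
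\begin{itemize}
\item[(i)] the three points $I_v=\{a_{vl}\}_l$ lie in one tame block $D_v$, and these blocks are at distance at least $R$ from each other and from the leaves;
\item[(ii)] the two ends of each line, which are leaves or points $u_{vl}$, are connected;
\item[(iii)] the clusters at time $t$ of the sets $I_v$ and of the lines are all different.
\end{itemize}
On this event, deleting $D_v$ splits the leaves of its component into three classes, while deleting any other block splits them into at most two. So the configuration determines $\sF$ and the $D_v$. It also determines the special edges, since each is the only open edge from $D_v$ toward one class. Let $\mathbf d_l$ be the pair of lengths between the ends of line $l$.

\begin{prop}\label{prop:lower}
Let $\varphi_l$ be test functions such that $\tau^{\varphi_l}\ge G^{\varphi_l}-\eta\Gb$ beyond distance $R/2$, with $\eta\le1$. Let $\sG^\varphi(\sF)$ be the diagram with lines $G^{\varphi_l}$. Then
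\[
 \EE\Bigl[\prod_l\varphi_l(\mathbf d_l);\cE(\sF)\Bigr]\ge\sG^\varphi(\sF)-C(\eta+\eps^c)\sGb(\sF).
\]
\end{prop}

\begin{proof}
Let $\mathcal A$ be the event that (i)--(iii) hold for given points $a,u$ with no edge deleted. An edge opens in $(s,t]$ with probability at least $\delta/\Omega$ times the probability that it is closed at time $t$. By uniqueness of the special edges, the left side is at least
\[
 \sum_{a,u}\prod_{v,l}\delta J(a_{vl}-u_{vl})\ \EE\Bigl[\prod_l\varphi_l(\mathbf d_l);\mathcal A\Bigr].
\]
The event $\mathcal A$ depends on the points only through their blocks. For tame blocks the same is true of the product, up to $\eps^{-C}\chi_s/\chi$. Sum first over the points in each pair of blocks $(D_v,B)$, and use
\[
 \prod J(D_v,B)\ge\prod z\rho(D_v,B)-\sum|k_s(D_v,B)|\prod_{\text{other pairs}}z\rho .
\]
In a term containing $|k_s(D_v,B)|$, condition on $B$ and on all the blocks $D_w$, and apply BK. The line through $B$ contributes at most $C\delta|B|\Gb$, and each other line at most $C\Gb$. Each $D_w$ receives the weight $C\mm(D_w)^3$, except that one factor $\mm(D_v)$ becomes $\delta^2e(D_v)$. By \eqref{eq:psi}, these terms total at most $\eps\sGb(\sF)$.

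In the main term, keep only the following positions. All points are $\ell'$-separated, where $\ell'\ll$ the radius of $\rho$; if $\theta\le2\theta_1$, they need only be distinct. The sets $I_v$ have diameter at most $\eps^{-5}\xi_s$, and are at distance at least $2R$ from each other and from the leaves. No line is longer than $W\xi$.

The probability that the $I_v$ are connected at time $s$ and lie in different clusters at time $t$ is at least $(1-\eps)\prod\tau_s(I_v)-\iota$, because $\Phi(D_v,D_w)\le\eps^{-C}\chi_s^2R^{-4}$. Now add the lines one at a time, using Proposition~\ref{prop:block}(c). This gives
\[
 \EE\Bigl[\prod_l\varphi_l;\mathcal A\Bigr]\ge\prod_v\tau_s(I_v)\prod_l\tau^{\varphi_l}-C\eps^{9/10}\prod_v\sGb_s(I_v)\prod_l\Gb-\iota .
\]
Insert the hypothesis, and move the ends of the lines at $v$ to one point of $I_v$. Summing over the other five points near $v$ gives $(\delta z)^3V_s\chi_s^3=V(1+O(\eps^c))$ in the first term, and at most $CV$ in the second. The omitted positions account for at most $\eps\sGb(\sF)$, by Lemma~\ref{lem:near} and the exponential decay of $G$.
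\end{proof}

Let $\mathcal D$ be the event that $I$ and $\{y,b\}$ are connected disjointly and lie in the same cluster. By BK, $\PP(\mathcal D)\le\DD$. The event $\mathcal D$ contains the disjoint events $\cE(\sF)$ for the bridged trees, and $\DD=\EE[X\beta^1(S)]$. So Propositions~\ref{prop:block} and \ref{prop:lower} give
\begin{equation}\label{eq:deficit}
 \sB-\eps^c\sBb\le\sum_{\sF\text{ bridged}}\PP(\cE(\sF))\le\PP(\mathcal D)\le\DD(I;y,b)\le\sB+\eps^c\sBb .
\end{equation}

\subsection{Replacement of the contact kernel}\label{ssec:rep}

\begin{prop}\label{prop:rep}
If $B_*$ exceeds a constant depending only on $\kappa$, and $\theta\ge\frac34\theta_1$, then there are $z=\lambda(1+O(\eps^{9/10}))$ and a uniform kernel $\rho$ with radius in $[\xi e^{-(B_*-1)W},\xi e^{-2W}]$ such that $\|J-z\rho\|_t\le\eps^{101}$.
\end{prop}

The estimates so far have relative precision $\eps^c$. We obtain $\eps^{101}$ by showing that passage to a later time contracts centered kernels. For a function $F$ of two clusters, put
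\[
 \ip F_s=\sum_b\EE\Bigl[\frac{F(K_s(0),K_s(b))}{|K_s(0)||K_s(b)|};\,b\notin K_s(0)\Bigr],
\]
and let $\iip\cdot_s$ be the product of two copies of this measure. Write $\MM=\mm\otimes\mm$ and $\Psi=\psi\otimes\psi$, formed at the time indicated on the bracket. Then $\|k\|_s=\ip{|k|\MM}_s$ and $\lambda_s=\ip{J\MM}_s$. Define
\[
 a_s(k)=\ip{|k|\Psi}_s+e^{-W},\qquad Q_s(k)^2=\ip{k^2\MM}_s/(\eps\chi_s).
\]
Let $\sigma_s$ be uniform on the ball of radius $W^3\xi_s$. For any symmetric probability kernel $\sigma$, conditioning on one cluster and using \eqref{eq:psi} gives
\begin{equation}\label{eq:sigma}
 \ip{\sigma\MM}_s\le1,\qquad\ip{\sigma(\Psi-\MM)}_s\le\eps^{90}.
\end{equation}

\begin{lemma}\label{lem:quad}
There is a constant $B_0$, independent of $A_*$ and $B_*$, with the following property. If $\theta_t-\theta_s=B_0W$, there are a number $\varkappa\le C$ and a function $0\le\mathcal S\le\varkappa\,\Psi\otimes\Psi$ such that
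\[
 Q_t(k)^2=\iip{(k\otimes k)\mathcal S}_s+O(e^{-3W})
\]
for all symmetric $k$ with range at most $W^3\xi_s$ and $\sum|k|\le3$. Moreover $Q_t(\sigma_s)^2\ge\varkappa-\eps^c$.
\end{lemma}

\begin{proof}
For different clusters at time $t$, $k$ is the sum of $k(A,B)$ over their blocks. Square this, obtaining two pairs $(A,B)$ and $(A',B')$. Root each pair at a uniform point of its first block, and translate the first root to $0$. Let $\ell=\xi e^{-2W}$. By the tree-graph inequality, the terms whose second root $x$ has $|x|<\ell$ contribute at most $C(\eps\chi)^{-1}\sum_{|x|\le3\ell}(\tau*\tau)^2\le e^{-3W}$.

For $|x|\ge\ell$, tame pairs are independent. Let $\Theta_x$ be the conditional mean, given the four blocks, of $|K_t(A)||K_t(B)|/\chi^2$ on the event $AA'|BB'$. Put $\mathcal S=(\eps\chi)^{-1}\sum_{|x|\ge\ell}\Theta_x$ for tame pairs whose two members are within $W^3\xi_s$, and $\mathcal S=0$ otherwise. By BK, $\Theta_x$ is at most the product of
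\[
 \chi^{-1}\sum_y\PP(A\lr A'\lr y\mid A,A'\text{ are blocks})
\]
and the same expression for $B,B'$.

This expression is at most $\psi(A)\psi(A')V\{G*G+\eps^c\Gb*\Gb\}(x)$. Indeed, \eqref{eq:blocksum} covers regular realizations. If the branching occurs in $A$, we get $\Phi(A,A')\sum_y\Phi(A,y)/\chi$, which is smaller by a factor $\eps^{-C}\chi_s/\ell^2$; likewise for $A'$. The other cases are covered by \eqref{eq:U} and Lemma~\ref{lem:near}, once $B_0$ is large. Since $V^2\sum(\Gb*\Gb)^2\le C\eps\chi$, we may take
\[
 \varkappa=(\eps\chi)^{-1}V^2\sum_x(G*G)(x)^2+\eps^c .
\]
Finally, with $\sigma=\sigma_s$,
\[
 \ip{\sigma^2\MM}_t=\chi^{-2}\sum\sigma(y)\sigma(x'-y')\PP(0x'a\,|\,yy'b).
\]
Proposition~\ref{prop:lower}, for the forest of two three-leaf trees, shows that this is at least $\eps\chi(\varkappa-\eps^c)$, with a smaller $c$.
\end{proof}

\begin{lemma}\label{lem:contract}
Let $r<s<t$ be spaced by $B_0W$ in $\theta$. Let $k$ be symmetric, with range at most $\xi_r$ and $\sum|k|\le3$. Then $a_s(k)\le Ca_r(k)$. If also $\ip{k\MM}_s=0$, then $a_t(k)\le\eps^ca_r(k)+e^{-W}$.
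\end{lemma}

\begin{proof}
Write $a=a_r(k)$, and let $\gamma\ge\eps^{10}$ be a positive power of $\eps$. Expand $k$ over the clusters at time $r$, condition on a pair of them, and use \eqref{eq:vol} and \eqref{eq:trunc}. This gives
\[
 \ip{|k|\MM}_s\le Ca,\qquad\ip{|k|\MM;\,|A|\wedge|B|\le\gamma M_s}_s\le C\sqrt\gamma\,a .
\]
Consider next the pairs $(A,B)$ for which more than half of the distances between $A$ and $B$ exceed $W^3\xi_s$. Their $|k|\MM$-mass is at most $2\chi_s^{-2}\sum_{|b|>W^3\xi_s}\tau_s*|k|*\tau_s(b)\le e^{-2W}$. All remaining pairs with both sizes above $\gamma M_s$ satisfy $\sigma_s(A,B)\ge\gamma^3\eps\chi_s$, because $M_s^2/(n\xi_s^6)\asymp\eps\chi_s$. Thus
\begin{equation}\label{eq:irreg}
 \ip{|k|\MM;\,\sigma_s<\gamma^3\eps\chi_s}_s\le C\sqrt\gamma\,a .
\end{equation}
Lemma~\ref{lem:quad} gives $Q_s(k)\le Ca$, so the pairs with $|k|>a\eps\chi_s/\gamma$ have mass at most $C\gamma a$. Hence, as a function of pairs of blocks,
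\begin{equation}\label{eq:split}
 k=k'+k'',\qquad|k'|\le\gamma^{-4}a\,\sigma_s,\qquad\ip{|k''|\MM}_s\le C\sqrt\gamma\,a,
\end{equation}
where $k'$ and $k''$ have disjoint supports. Take $\gamma=\eps^{10}$ and use \eqref{eq:psi} and \eqref{eq:sigma} to get
\begin{equation}\label{eq:PsiM}
 \ip{|k|(\Psi-\MM)}_s\le C\eps a .
\end{equation}
This proves the first assertion.

Now let $\mathcal S^*=\varkappa\Psi\otimes\Psi-\mathcal S$, which is nonnegative. By Lemma~\ref{lem:quad} and \eqref{eq:sigma}, $\iip{(\sigma_s\otimes\sigma_s)\mathcal S^*}_s\le\eps^c$. If $k$ is centered, then $|\ip{k\Psi}_s|\le C\eps a$ by \eqref{eq:PsiM}. So \eqref{eq:split} yields
\[
 Q_t(k)^2=\varkappa\ip{k\Psi}_s^2-\iip{(k\otimes k)\mathcal S^*}_s+O(e^{-3W})\le C(\eps+\gamma^{-8}\eps^c+\sqrt\gamma)\,a^2 .
\]
Taking for $\gamma$ a small power of $\eps$, we get $Q_t(k)\le\eps^ca$. By \eqref{eq:irreg} at time $t$ and Cauchy--Schwarz,
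\[
 \ip{|k|\MM}_t\le C\sqrt\gamma\,a+\gamma^{-3/2}Q_t(k).
\]
Choose $\gamma$ again, and add \eqref{eq:PsiM} at time $t$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rep}]
Take $s_0<\dots<s_{2j}=t$ spaced by $B_0W$ in $\theta$, and let $\rho$ have radius $\xi_{s_0}$. By Proposition~\ref{prop:block}(c), $\ip{\rho\MM}=1+O(\eps^{9/10})$ at all these times. Choose $z_i$ so that $k_i=J-z_i\rho$ is centered at time $s_{2i-1}$; then $0<z_i\le2$. We have
\[
 |z_i-z_{i-1}|\le2\|k_{i-1}\|_{s_{2i-1}}\le Ca_{s_{2i-2}}(k_{i-1}).
\]
So \eqref{eq:sigma} and Lemma~\ref{lem:contract} give $a_{s_{2i}}(k_i)\le\eps^ca_{s_{2i-2}}(k_{i-1})+e^{-W}$. The initial value is at most $C\eps^{-4}$. Hence $\|k_j\|_t\le\eps^{101}$ for a value of $j$ depending only on $c$. The estimate on $z=z_j$ follows from $|\lambda-z\ip{\rho\MM}_t|\le\|k_j\|_t$, and any $B_*\ge jB_0+2$ will do.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:stat}}\label{ssec:flow}
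Let $\theta\ge\frac32\theta_1$. Choose $s$ with $W\le\theta_t-\theta_s\le2W$, and keep it fixed while $\theta_t$ runs over an interval of length one. Let $z=z_s$ and $\rho=\rho_s$, with radius $\ell$.

For a kernel $k$ of range at most $\xi_s$ with $\sum|k|\le3$, let $\mathcal N_k(b)$ be the mean of $\sum|k(A,B)|$ over pairs of different blocks such that $0\lr A$ and $B\lr b$ disjointly, by paths otherwise avoiding $A\cup B$. By \eqref{eq:U}, $\mathcal N_k\le U*E_s*U$, where $E_s(b)$ is the summand in $\chi_s^2\|k\|_s$. Moreover $E_s\le\tau_s*|k|*\tau_s\le\iota\Gb^{(1)}_t$ beyond distance $\eps^{-5}\xi_s$. Hence
\begin{equation}\label{eq:N}
 \sum_b\mathcal N_k(b)\le\eps^{-1}\|k\|_s\chi^2,\qquad
 \mathcal N_k(b)\le(\eps^{-1}\|k\|_s+\iota)\,\Gb^{(1)}*\Gb^{(1)}(b)\quad(|b|\ge\eps\xi).
\end{equation}
Russo's formula now gives
\[
 \dot\tau(b)=z\sum_{x,y}\rho(x-y)\bigl\{\tau(x)\tau(b-y)-\DD(0x;y,b)\bigr\}+O(\mathcal N_{k_s}(b)).
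\]
With Proposition~\ref{prop:block}(c), this proves \eqref{eq:ode}. For $\theta\le2\theta_1$, \eqref{eq:ode} follows from Lemma~\ref{lem:start}. In the same way,
\[
 \partial_t\EE|K|^2=3z\sum_y\rho(y)\EE[|K(0)|^2|K(y)|;0\nlr y]+O(\eps^{90}\chi^4).
\]

We evaluate the deficits by \eqref{eq:deficit}. Put $\Pi=V^2G\cdot(G*\rho*G)$ and $\Pi_0=\sum_x\Pi(x)$. This is a loop of three lines. Give them heat-kernel times $l_0,l_1,l_2$ with sum $\Sigma$, where $l_0$ belongs to the bridge. For $f$ homogeneous of degree one, the loop weighted by $f$ is, up to $O(\eps^2)$,
\begin{equation}\label{eq:loop}
 \frac{V^2Z^3}{n}\int f(l_0,l_1,l_2)\frac{e^{-\Sigma}}{(4\pi\Sigma)^3}\,dl_0\,dl_1\,dl_2=g\,\EE f(u_0,u_1,u_2),
\end{equation}
where $(u_0,u_1,u_2)$ is uniform on the simplex $u_0+u_1+u_2=1$. Without a weight the integral is cut off by $\rho$, and
\[
 \Pi_0=g\bigl(\log(\xi^2/\ell^2)+c_*\bigr)+O(\eps^2)
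\]
for an absolute constant $c_*$. The second moment $\frac1{12}\sum|x|^2\Pi/\xi^2$ corresponds to $f=l_0(l_1+l_2)/\Sigma$, with mean $1/6$. A loop with one more vertex, $V^2G^{*4}(0)/\chi$, corresponds to $f=l_1$, with mean $1/3$. Of the three bridged trees for $|I|=3$, one contains the loop $\Pi_0$ and two contain this longer loop. The errors $\eps^c\sBb$ contribute $O(\eps^{1+c})$ in relative terms. Therefore
\begin{equation}\label{eq:three}
\begin{aligned}
 \dot\chi&=z\chi^2\bigl(1-\Pi_0+O(\eps^{1+c})\bigr),\\
 \partial_t(\chi^2/Z)&=z\chi^2\xi^2\bigl(2(1-\Pi_0)-g/6+O(\eps^{1+c})\bigr),\\
 \partial_t(V\chi^3)&=3zV\chi^4\bigl(1-\Pi_0-2g/3+O(\eps^{1+c})\bigr).
\end{aligned}
\end{equation}
By (H2), an increment $\Delta\theta\le1$ changes $\Pi_0$ by $g\Delta\theta+O(\eps^{1+c})$. So, up to $O(\eps^{1+c})$,
\[
 \Delta\log\lambda=-g\Delta\theta,\qquad\Delta\log Z=\tfrac16g\Delta\theta,\qquad\Delta\log V=-2g\Delta\theta .
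\]
Hence $\Delta(1/g)=\frac72\Delta\theta+O(\eps^c)$. With $g_0=(128\pi^3\varsigma^3n)^{-1}\asymp1/n$, Lemma~\ref{lem:start} gives
\[
 1/g=1/g_0+\tfrac72\theta+O(\eps^{c-1}).
\]
The sum of $\eps^{1+c}$ over unit steps in $\theta$ is $O(n^{-c})$. Thus $\lambda$, $V$ and $\varsigma Z$ equal $1+\frac72g_0\theta$ raised to the powers $-2/7$, $-4/7$ and $1/21$, multiplied by factors $1+O(n^{-c})$. These factors converge if $\theta\to\infty$.

This recovers (H2), with an absolute constant in place of $A_*$ and $O(\eps^{2/5})$ in place of $\eps^{1/3}$. Lemma~\ref{lem:two} then recovers (H1) with an absolute constant, and it improves (H4). Lemma~\ref{lem:start} and Proposition~\ref{prop:rep} improve (H3). Take $\kappa$ from Lemma~\ref{lem:two}, then $B_*$, then $A_*$ larger than twice the absolute constants, and finally $n$ large. Every condition is recovered with room to spare, also slightly beyond its stated range. On compact subintervals of $[0,t_c)$, cluster sizes have uniformly exponential tails. So the conditions are equicontinuous in $t$ there, uniformly in $x$ and in the kernels. Since $\mathrm H(t_0)$ holds, the supremum of the admissible $t_*$ is $t_c$. \qed

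\section{Proofs of Theorems \ref{thm:sir} and \ref{thm:tree}: lengths in the epidemic}\label{sec:dyn}

\subsection{Strategy}
Now $n$ is fixed and $t\uparrow t_c$. Constants may depend on $n$. Unless both lengths are needed, $\dd,T,Y$ stand for $\dd_i,T_i,Y_i$ with either $i$. The number of open pivotal edges is a lower bound for $\dd$, and counting points on a path gives an upper bound. So Russo's formula and BK give
\begin{equation}\label{eq:Ycrude}
 \lambda/C\le Y\le1,\qquad\sum_x\EE[e^{\dd(0,x)/(3\chi)};0\lr x]\le2\chi .
\end{equation}
These bounds differ by a power of $\theta$. We first show that $T$ is the true scale of all lengths, including the diameter. We then find the joint law of lengths and displacements along a line. That law determines how much is gained when a new edge closes a cycle, and hence the asymptotics of $Y$. Finally we pass from $t<t_c$ to $t_c$.

\subsection{The effect of a new edge}
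Contracting a connected set of graph diameter $r$ lowers $\dd$ by at most $r$. For $\dd_2$, note that the unit current in the contracted graph is acyclic, so at most one unit passes through the new point. It can be routed through the set along a mixture of paths of length at most $r$, at an energy cost at most $r$.

Let $F=\varphi(\mathbf d(0,b))\one_{0\lr b}$ for a test function $\varphi$. Let $\Delta_{xy}F$ be its change when a unit edge is added between $x$ and $y$. Take $s,z,\rho$ as in \S\ref{ssec:flow}; by \eqref{eq:three}, $z=\lambda(1+O(\eps^{9/10}))$.

\begin{lemma}\label{lem:russo}
We have
\[
 \dot\tau^\varphi(b)=\frac z2\sum_{x,y}\rho(x-y)\EE\Delta_{xy}F+\mathrm{err}(b),
\]
where $\sum|\mathrm{err}|\le\eps^{50}\chi^2$, and $|\mathrm{err}(b)|\le\eps^{50}\Gb*\Gb(b)$ for $|b|\ge\eps\xi$.
\end{lemma}

\begin{proof}
The derivative is $\frac12\sum J(x-y)\EE[\Delta_{xy}F;xy\text{ closed}]$. If $\Delta_{xy}F\ne0$, the new edge lies on a self-avoiding path from $0$ to $b$. The expected number of such ordered pairs, weighted by $J$ or $\rho$, is at most $C\Gb*\Gb(b)$. If the edge $xy$ is open, or $x$ and $y$ lie in one tame block, then $|\Delta_{xy}F|\le\eta:=\eps^{-4}\chi_s/\chi$. We discard these pairs.

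For different blocks $A,B$, contract each to a point, and let $\Delta_{AB}F$ be the further change when the two points are identified. If the blocks are tame, $|\Delta_{xy}F-\Delta_{AB}F|\le\eta$ for $x\in A$ and $y\in B$. If $\Delta_{AB}F\ne0$, the pair is counted in the definition of $\mathcal N_k(b)$, in one order or the other. By \eqref{eq:N} for $k=J$ and $k=\rho$, we may exchange $\Delta_{xy}F$ and $\Delta_{AB}F$ under either kernel. Then \eqref{eq:N} for $k=k_s$ replaces $J$ by $z\rho$.
\end{proof}

A new edge either creates the connection from $0$ to $b$ or closes a cycle. So the main term of Lemma~\ref{lem:russo} is
\begin{equation}\label{eq:mergecut}
 z\sum_{x,y}\rho(x-y)\Bigl\{\EE\bigl[\varphi(\mathbf d(0,x)+\mathbf d(y,b)+(1,1));0x|yb\bigr]+\EE[w\,\Delta_{xy}F]\Bigr\}.
\end{equation}
Here $w$ is the indicator of the event $\mathcal D$ for $(0x;y,b)$, halved if the corresponding event for $(0y;x,b)$ also occurs. In particular $\one_{\cE(\sF)}\le w\le\one_{\mathcal D}$ for the bridged tree $\sF$.

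Apply this to $(\dd\wedge l_*)/l_*$ with $l_*=W\chi$, keeping $l_*$ fixed over a unit interval of $\theta$. Use \eqref{eq:Ycrude} for the truncation error and Proposition~\ref{prop:block}(c) for the deficits. The quantity $\sum_b\EE[\dd\wedge l_*;0\lr b]$ differs from $Y\chi^2$ by at most $\eps^{10}\chi^2$, and its derivative is $\lambda\chi^3(2Y+O(\eps^{4/5}))$. Since $Y\ge\eps^{2/7}/C$,
\begin{equation}\label{eq:Yslow}
 \Delta\log Y=O(\eps^{1/2})\qquad(\Delta\theta\le1).
\end{equation}

\subsection{Moments and tightness}
Write $v=|K|/M$, and define measures
\[
 \bN=V\chi\,\PP,\qquad\PP^*=v\,\bN .
\]
Then $\PP^*$ is the size-biased probability law, and $\EE^*v=1$. Let $f(A)$ be one plus the $\dd$-diameter of the cluster $A$, and set $\Lambda_t=\EE^*f(K)/T$. Fix an integer $q\ge1$. Choose a mesoscopic $s$ early enough in terms of $q$, and put $\nu=\chi/\chi_s$.

\begin{lemma}\label{lem:mom}
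Let $r\le t$ and $\chi_r\ge\eps^{12}\chi$. Then at time $r$,
\[
 \EE[\dd(0,x)^q;0\lr x]\le C(\Lambda_sY_r)^q\,\Gb_r^{*(q+1)}(x)\qquad(|x|\ge\xi e^{-W}),
\]
and $\sum_x\EE[\dd(0,x)^q;0\lr x]\le C\chi_r(\Lambda_sT_r)^q$.
\end{lemma}

\begin{proof}
Bound $\dd(0,x)$ by the sum of $f(D)$ along a self-avoiding path in the block graph, and expand the $q$th power. Consider tuples of tame blocks at distance at least $R$ from each other and from $0$ and $x$. As in \eqref{eq:blocksum}, they contribute at most
\[
 q!\,\EE\bigl[\psi(K_s)^2f(K_s)/|K_s|;\text{tame}\bigr]^q\,(G_r^+)^{*(q+1)}(x).
\]
By \eqref{eq:psi}, the expectation is at most $\Lambda_sY_s+\eps^{90}$. Also $Y_s\le2Y_r$ by \eqref{eq:Yslow}.

For the other tuples use $f\le2\eps^{-2}\chi_s$, and mark each block except the one containing $0$ by the edge through which the path enters it. With $j$ distinct marks, BK gives at most $\eps^{-C}\chi_s^{q-j}\Gb_r^{*(j+1)}(x)$. For $j<q$ this gains a power of $\chi_s/|x|^2$. For $j=q$, some mark is near another mark or an endpoint, and Lemma~\ref{lem:near} applies. Finally, the points with $|x|<\xi e^{-W}$ contribute negligibly to the sum, by the BK bound $C\sum_{j\le q}\tau_r^{*(j+1)}(x)$.
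\end{proof}

Let $d_*$ be $\nu^{-1}$ times the distance in the block graph, viewed as a pseudometric on $K$. Let $B_*(x,\eta)$ denote its balls. Let $\mathcal B$ be the event that the sum of $\psi-\mm$ over the blocks of $K$ exceeds $u_0=\eps^{70}M/\chi_s$. By \eqref{eq:U} and \eqref{eq:psi}, that sum has mean at most $\eps^{96}\nu$. Hence $\bN(\mathcal B)\le\eps^{26}$.

\begin{lemma}\label{lem:mass}
For $\eps^{12}\le\eta\le1$ and $\gamma\ge\eps^{70}$,
\[
 \bN\bigl(\mathcal B^c,\ \exists x\in K:\ B_*(x,\eta)\ne K,\ |B_*(x,\eta)|\le\gamma M\bigr)\le C\gamma\eta^{-4}.
\]
\end{lemma}

\begin{proof}
We adapt the recursion of Kozma and Nachmias \cite{KN} to the block graph. A \emph{state} consists of finitely many sets conditioned to be blocks, some declared active and the rest deleted. Explore the block graph breadth first from the active blocks. Let $w_j$ be the sum of $\psi$ over generation $j$. Let $\mathcal A_k$ be the event that $w_k>0$ and that the sum of $\psi-\mm$ over generations $1,\dots,k$ is at most $u_0$. Put $\Gamma(k)=\sup\PP(\mathcal A_k)/w_0$, the supremum being over all states.

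If $w_1+\dots+w_{3k}\le u$, then $w_j\le u/k$ for some $j\in[k,2k)$. Restarting at the first such $j$ gives
\begin{equation}\label{eq:thin}
 \PP(\mathcal A_{3k},\ w_1+\dots+w_{3k}\le u)\le w_0\Gamma(k)^2u/k .
\end{equation}
Suppose instead that the sum exceeds $u$ and that $\mathcal A_{3k}$ holds. If $u\ge2u_0$, at least $u\chi_s/2$ points are reached. By \eqref{eq:vol} and \eqref{eq:trunc}, this has probability at most $Cw_0(V\chi_su)^{-1/2}$. For arbitrary $u$, at least $\eps^2u\chi_s/4$ points are reached. A union bound over the edges leaving the active blocks then gives the same estimate with $\eps^{-2}$ in place of $C$.

Suppose that $V\chi_sk\Gamma(k)\le y$, with $y\ge1$. Take $u=V\chi_sk^2y^{-4/3}$. Then $V\chi_s\,3k\,\Gamma(3k)$ is at most $C\eps^{-2}y^{2/3}$, and at most $Cy^{2/3}$ if $u\ge2u_0$. Since $\Gamma(1)\le\delta\chi_s$, we may start at $k=1$ with $y=e^{2/\eps}$. After $C\log(1/\eps)$ steps we have $y\le C\eps^{-6}$. From $k\ge\eps^{13}\nu$ on, $u\ge2u_0$, and $C\log\log(1/\eps)$ further steps give $y\le C$. Hence
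\[
 \Gamma(k)\le\frac C{V\chi_sk}\qquad(k\ge\eps^{12}\nu/20).
\]

Now put $k=\lfloor\eta\nu/10\rfloor$ and $u=2\gamma M/\chi_s$, and let $x$ be as in the statement. The blocks of $B_*(x,\eta)$ have total $\psi$-weight at most $u$. If $x$ is within $4k$ steps of $0$, the event in \eqref{eq:thin} occurs for the state consisting of $K_s$. Otherwise consider the $k$ blocks $A$ on a geodesic from $0$ to $x$ whose distance from $x$ lies in $[3k,4k)$. For each of them that event occurs, in the state where $A$ is active and all other blocks at most as far from $0$ are deleted. The total $\psi$-weight of $K$ has mean at most $2\nu$. By Markov's inequality, the probability in question is at most $C(\nu/k)\Gamma(k)^2u/k\le C\gamma\eta^{-4}/(V\chi)$.
\end{proof}

\begin{prop}\label{prop:tight}
$\Lambda_t$ stays bounded as $t\uparrow t_c$. For small $\gamma>0$,
\begin{equation}\label{eq:thinlong}
 \limsup_{t\uparrow t_c}\bN(v\le\gamma,\ \operatorname{diam}_\dd K\ge T)\le C\gamma^{1/3}.
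\end{equation}
Moreover, the maximum of $\dd(x,y)/T+|x-y|/\xi$ over $x,y\in K$ with $d_*(x,y)\le\eta$ tends to $0$ in $\PP^*$-probability as $t\uparrow t_c$ and then $\eta\to0$.
\end{prop}

\begin{proof}
We use chaining as in \cite{GRR}. Let $\eta_i=2^{-i}$ run over the dyadic numbers in $[\eps^{12},1]$, and let $\chi_{r_i}=\eta_i\chi$. Given the configurations at times $s$ and $t$, an edge that opened in $(s,t]$ did so after $r_i$ with probability at most $C/(\eta_i\nu)$, independently of the others. So if $d_*(0,y)\le3\eta_i$, then $0\lr y$ at time $r_i$ with conditional probability at least $1/C$. Since lengths decrease with time, we can bound sums over such $y$ by sums at time $r_i$.

First, by Lemma~\ref{lem:tame}, except with probability $\iota$ we have $\dd/T+|x-y|/\xi\le C\eps$ for all pairs within the smallest $\eta_i$. Second, put
\[
 \Sigma_i=M^{-2}\sum_{x,y\in K}(\dd(x,y)/T)^{40}\,\one\{d_*(x,y)\le3\eta_i\},
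\]
with the indicator omitted for $i=0$. At time $r_i$, the normalized first moment of $\dd$ is $T_{r_i}\le2\eta_iT$. Interpolate between this and Lemma~\ref{lem:mom} with $q=80$. For an absolute $\alpha>0$, translation invariance gives
\begin{equation}\label{eq:Sigma}
 \bN[\Sigma_i/v]\le C\eta_i^{41}\Lambda_s^{40(1-\alpha)} .
\end{equation}
For $|x-y|/\xi$ in place of $\dd/T$, (H1) gives the bound $C\eta_i^{21}$.

Let $\zeta$ be the largest number in $(0,1]$ such that $|B_*(x,\eta_i)|\ge\zeta\eta_i^5M$ for all these balls other than $K$ itself. By Lemma~\ref{lem:mass},
\begin{equation}\label{eq:zeta}
 \bN(\zeta\le w)\le Cw,\qquad\PP^*(\zeta\le w)\le C\sqrt w\qquad(\eps^{10}\le w<1).
\end{equation}
The second bound follows from the first by Cauchy--Schwarz.

Let $\omega_j$ be the maximum of $\dd(x,y)/T$ over $d_*(x,y)\le\eta_j$, with no restriction if $j=0$. To bound it, first increase $j$ as long as $B_*(x,\eta_{j+1})=K$. Unless we reach the smallest scale, all balls of radius $\eta_i$ with $i\ge j$ then have at least $\zeta\eta_i^5M/32$ points. Pass from $x$ to $y$ through uniform random points of the balls $B_*(x,\eta_i)$ and $B_*(y,\eta_i)$. The triangle inequality and Jensen's inequality give
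\begin{equation}\label{eq:chain}
 \omega_j\le C\eps+C\zeta^{-1/20}\sum_{i\ge j}(\eta_i^{-10}\Sigma_i)^{1/40}.
\end{equation}
Now $\EE^*[\Sigma_i/v^2]=\bN[\Sigma_i/v]$. By H\"older's inequality, \eqref{eq:Sigma} and \eqref{eq:zeta},
\[
 \EE^*[\omega_j;\zeta>\eps^{10}]\le C\eps+C\eta_j^{3/4}\Lambda_s^{1-\alpha}.
\]
On $\{\zeta\le\eps^{10}\}$, tameness gives $\omega_0\le\eps^{-3}$, so this event contributes at most $C\eps^2$. Taking $j=0$ yields $\Lambda_t\le C+C\Lambda_s^{1-\alpha}$ for all $t$ near $t_c$. Since $\Lambda$ is locally bounded, it is bounded.

The last assertion follows, by the same argument for Euclidean distance. Finally, \eqref{eq:Sigma} and \eqref{eq:chain} give $\bN(v\le\gamma,\ \zeta>w,\ \omega_0\ge1)\le C\gamma/w^2+\iota$. Take $w=\gamma^{1/3}$ and use \eqref{eq:zeta}.
\end{proof}

Lemma~\ref{lem:mom} now holds without the factor $\Lambda_s$, for every $q$.

\subsection{The law of the lengths}

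\begin{lemma}\label{lem:marked}
Let $\varphi$ take values in $[0,1]$, and have Lipschitz constant at most $y\ge1$ as a function of $(\dd_1/T_1,\dd_2/T_2)$. Then $|\tau^\varphi-G^\varphi|\le y\eps^c\Gb$ beyond any mesoscopic distance.
\end{lemma}

\begin{proof}
For $|x|\le\xi$ we have $\EE[\dd(0,x);0\lr x]\le CT(|x|/\xi)\Gb(x)$. This follows from Lemma~\ref{lem:mom} and \eqref{eq:conv}, or from the bound $\tau*\tau$ when $|x|\le\eps\xi$. So for $|x|\le\eps^{c'}\xi$, both $\tau^\varphi$ and $G^\varphi$ are within $Cy\eps^{c'}\Gb+\eps^c\Gb$ of $\varphi(0)G$. For $|x|\ge W^2\xi$ the claim follows from (H1). For the remaining $x$ we take Fourier transforms in the lengths.

Write $\tau^\omega,G^\omega$ for $\varphi=e^{i\omega\cdot\mathbf d}$, and suppose $|\omega_i|T_i\le\eps^{-c''}$ for a small $c''$. By Lemma~\ref{lem:russo}, \eqref{eq:mergecut} and Proposition~\ref{prop:block}(c), $\tau^\omega$ satisfies the first estimate in \eqref{eq:ode} at all times $r\le t$ with $\chi_r\ge\eps^2\chi$. Also $|\tau^\omega|\le\tau$ and $|\dot\tau^\omega|\le2\tau*J*\tau$.

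Follow the three steps of \S\ref{ssec:two}, with $\pp=\tau^\omega/\chi$. As comparison function take $G^\omega/\chi$, with $\xi_r^2$ and $T_i(r)$ replaced by their values at $t$ multiplied by $\chi_r/\chi$. By (H2) and \eqref{eq:Yslow}, this alters those parameters by a relative amount $O(\eps^{1/4})$. The continuum transform $(1+\xi^2|\vartheta|^2-i\sum\omega_jT_j)^{-1}$ then solves the limiting equation exactly. Step~1 applies because, by symmetry and Lemma~\ref{lem:mom},
\[
 \hat\pp(\vartheta)=1-\xi^2|\vartheta|^2+i\sum\omega_jT_j+O\Bigl(\bigl(\xi^2|\vartheta|^2+\sum|\omega_j|T_j\bigr)^2\Bigr).
\]
Step~2 starts when $\chi_r=\eps\chi$. At that time $\|\tau^\omega-\tau\|_1\le\eps^{1/2}\chi_r$, so the required initial estimate follows from the case $\omega=0$. Step~3 then gives
\[
 |\tau^\omega(x)-G^\omega(x)|\le\eps^c\chi n^{-1}\xi^{-6}\qquad(|x|\ge\eps^{c}\xi).
\]

Finally, cut $\varphi$ off at rescaled length $\eps^{-c'''}$, which is allowed by Lemma~\ref{lem:mom}. Convolve it with a kernel whose transform is supported in $|\omega_i|T_i\le\eps^{-c'''}$, and apply Fourier inversion. The claim follows on taking $c'''$ small, and then $c'$ smaller still.
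\end{proof}

Let $f$ be a function of the rescaled lengths of all the lines of $\sF$, with values in $[0,1]$ and Lipschitz constant one. Let $\sG^f(\sF)$ be the diagram in which $f$ is evaluated at the heat-kernel times of the lines, used for both lengths. Then
\begin{equation}\label{eq:markedtree}
 \EE[f;\cE(\sF)]\ge\sG^f(\sF)-\eps^c\sGb(\sF).
\end{equation}
Indeed, take a partition of unity by products of tent functions, of mesh $\eps^{c'}$, on the cube of side $\eps^{-c'}$. Apply Proposition~\ref{prop:lower} and Lemma~\ref{lem:marked} to each of its $\eps^{-Cc'}$ members, and choose $c'$ small.

On $\cE(\sF)$, the length between two leaves is the sum of the lengths of the intervening lines, up to $\eps^{-C}\chi_s$. If an edge is added between two leaves, the series and parallel laws hold with the same error. To see this, contract the blocks $D_v$.

\subsection{The scales of distance and resistance}

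\begin{prop}\label{prop:Y}
As $t\uparrow t_c$, both $Y_1\theta^{3/14}$ and $Y_2\theta^{5/21}$ have finite positive limits.
\end{prop}

\begin{proof}
Fix a unit interval of $\theta$, and a cutoff $l_*\asymp\eps^{-c'}T$, where $c'$ is small compared with the exponents obtained so far. By Lemma~\ref{lem:mom} with large $q$, truncating lengths at $l_*$ changes $Y\chi^2$ by a relative amount at most $\eps^{10}$. We evaluate \eqref{eq:mergecut} for $(\dd\wedge l_*)/l_*$, summed over $b$.

Let $\sF$ be the bridged tree of $(0x;y,b)$. In units of $T$, let $l_0$ be the length of the bridge. Let $l_1,l_2$ be the lengths of the lines to $x,y$, and $l_3,l_4$ those of the lines to $0,b$. By \eqref{eq:deficit}, we may apply \eqref{eq:markedtree} to $f$ and to $1-f$ and obtain equality up to $\eps^c\sBb$. We may also replace $w$ by $\one_{\cE(\sF)}$, with the same error.

\medskip\noindent\textbf{A. Edges that close a cycle.} The new edge puts a path of length $l_1+l_2$ in parallel with the bridge. The decrease in length is $T\{l_0-P(l_0,l_1+l_2)\}$, where
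\[
 P(a,b)=a\wedge b\ \text{ for }\dd_1,\qquad P(a,b)=\frac{ab}{a+b}\ \text{ for }\dd_2 .
\]
By \eqref{eq:loop}, these edges contribute
\[
 -z\chi^2T\bigl\{g\,\EE[u_0-P(u_0,1-u_0)]+O(\eps^{1+c})\bigr\}.
\]

\medskip\noindent\textbf{B. Edges that merge two clusters.} Truncating the two summands separately changes the result by $O(\eps^{10}\chi^2T)$. By symmetry, it suffices to treat $\dd(0,x)$ and double the answer. For a function $f$ of $\dd(0,x)$ with values in $[0,1]$,
\[
 \EE[f;0x|yb]=\EE[f;0\lr x]\,\tau(b-y)-\EE[fX\beta^1(S)],
\]
in the notation of Proposition~\ref{prop:block} with $I_1=\{0,x\}$. We claim that the last expectation is $\EE[f;\cE(\sF)]+O(\eps^c\sBb)$.

By Proposition~\ref{prop:block}(a), it is at most $\EE[fX\hh]$ up to a negligible error. Also $\EE[f;\cE(\sF)]\le\EE[fX\hh]$. To see this, let $D$ be the block where the lines to $y$ and $b$ meet. On $\cE(\sF)$, the cluster $S'$ of $0$ in the graph without $D$ contains $x$, and is joined to $D$ by exactly one open edge. Condition on $D$, on $S'$, and on the edges meeting $S'$. Then $\dd(0,x)$ is determined and $D\subset S$, while the two remaining connections have probability at most $\Phi(D,y)\Phi(D,b)$. Thus $\EE[\,\cdot\,X\hh]$ dominates both measures. All three have total mass $\sB+O(\eps^c\sBb)$, by \eqref{eq:deficit} and Proposition~\ref{prop:block}(b). This proves the claim.

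On $\cE(\sF)$, $\dd(0,x)$ is $T(l_3+l_1)$ up to $\eps^{-C}\chi_s$. The external length $l_3$ has mean one and multiplies $\Pi_0$. The length $l_1$ gives $g\,\EE u_1$, by \eqref{eq:loop}. So merging edges contribute
\[
 z\chi^2T\bigl\{2(1-\Pi_0)-g\,\EE[u_1+u_2]+O(\eps^{1+c})\bigr\}.
\]

\medskip
Add the two contributions and compare with the first line of \eqref{eq:three}. This gives
\[
 \Delta\log Y=-\bigl(1-\EE P(u_0,1-u_0)\bigr)\,g\,\Delta\theta+O(\eps^{1+c}).
\]
The variable $u_0$ has density $2(1-u)$ on $[0,1]$. So $\EE P$ equals $1/4$ for $\dd_1$ and $1/6$ for $\dd_2$. Since $g=2/(7\theta)+O(\theta^{-1-c})$, the errors are summable, and the exponents are $\frac34\cdot\frac27=\frac3{14}$ and $\frac56\cdot\frac27=\frac5{21}$.
\end{proof}

\subsection{Convergence of the cluster}
Rescale $K_t$ by dividing mass by $M$, positions by $\xi$, and $\dd_i$ by $T_i$. Let $f$ be a bounded Lipschitz function of the rescaled positions and both distance matrices of $0,x_1,\dots,x_j$. Proposition~\ref{prop:upper} and \eqref{eq:markedtree}, with the disjointness of the events $\cE(\sF)$, show that
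\[
 \bN\Bigl[M^{-j}\sum_{x_1,\dots,x_j\in K}f\Bigr]\longrightarrow\sum_\sF\int f\prod_{\text{lines}}e^{-l}h_l(x)\,dl\,dx .
\]
Here $l$ and $x$ are the length and displacement of a line, and the two limiting distance matrices coincide. The powers of $V$ and $\chi$ cancel, since a binary tree with $j+1$ leaves has $j-1$ internal vertices and $2j-1$ lines. For $j=1$, Lemma~\ref{lem:marked} is used directly.

By Aldous's Theorem, the right side is the corresponding moment of $e^{-v/2}\NN$. Under $ve^{-v/2}\NN$, the mass $v$ has an exponential moment, so the method of moments applies. For each $\gamma>0$, the mass together with any finite uniform sample converges in law under $\bN(\,\cdot\,;v\ge\gamma)$, to its law under $e^{-v/2}\NN(\,\cdot\,;v\ge\gamma)$.

On $\{v\ge\gamma\}$ we have $\bN\le\PP^*/\gamma$. By \eqref{eq:zeta} and the tightness of $v$, a sufficiently large sample meets every $d_*$-ball of a given radius with high probability. By Proposition~\ref{prop:tight}, it then approximates every point of $K$ in both metrics and in position. Its empirical measure approximates the normalized mass measure, since a bounded number of such balls cover $K$. The same is true in the limiting tree. So the convergence holds in the spatial Gromov--Hausdorff--Prokhorov topology, and the two metrics are uniformly close. This is the lower-mass argument of \cite{ALW}.

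\begin{proof}[Proof of Theorem~\ref{thm:tree}]
By Proposition~\ref{prop:stat}, $t_c-t\le C/(\lambda\chi)$ and $V\asymp\lambda^2$. So Lemma~\ref{lem:hell} shows that the laws of $K$ at $t$ and $t_c$ have squared Hellinger distance at most $C/(V\chi)$. Given $m$ and a small fixed $\gamma$, choose $t$ with $\gamma M_t=m$. We have just shown that
\[
 \PP(|K_t|\ge m)\sim\frac1{V\chi}\int_\gamma^\infty\frac{e^{-v/2}}{\sqrt{2\pi v^3}}\,dv,
\]
and the integral is asymptotic to $\sqrt{2/(\pi\gamma)}$ as $\gamma\to0$. By Cauchy--Schwarz, the restrictions of the two laws to $\{|K|\ge m\}$ differ in total variation by at most $C\gamma^{1/4}$ times this probability.

Let $m\to\infty$ and then $\gamma\to0$. By scaling, the tilt $e^{-v/2}$ disappears. We obtain
\begin{equation}\label{eq:tail}
 \PP_{p_c}(|K|\ge m)\sim\sqrt{2/(\pi Vm)},
\end{equation}
and convergence to $\NN(\cdot\mid v\ge1)$ with length scales $Y_i\sqrt{m/V}$ and spatial scale $Z^{-1/2}(m/V)^{1/4}$. The parameters are evaluated at $\theta\sim\frac12\log m$, so their asymptotics do not depend on $\gamma$. By Propositions~\ref{prop:stat} and \ref{prop:Y}, the logarithmic exponents are
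\[
 \tfrac27-\tfrac3{14}=\tfrac1{14},\qquad\tfrac27-\tfrac5{21}=\tfrac1{21},\qquad\tfrac17-\tfrac1{42}=\tfrac5{42}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sir}]
Given $k$, choose $t$ with $T_1=k$, so that $\theta\sim\log k$. By Theorem~\ref{thm:tree}, \eqref{eq:tail} and scaling, the rescaled critical cluster converges under $V\chi\,\PP_{p_c}(\,\cdot\,;v\ge\gamma)$ to $\NN(\,\cdot\,;v\ge\gamma)$, for each $\gamma>0$. The height is continuous in our topology, and has no atom under $\NN$.

The event $\{v<\gamma,\ X_k\ne\emptyset\}$ is determined by exploring at most $\lceil\gamma M\rceil$ points. By Lemma~\ref{lem:hell}, \eqref{eq:trunc} and \eqref{eq:thinlong},
\[
 \limsup_{k\to\infty}V\chi\,\PP_{p_c}(v<\gamma,\ X_k\ne\emptyset)\le C\gamma^{1/3}+C\gamma^{1/2}.
\]
Letting $\gamma\to0$ gives
\[
 \PP_{p_c}(X_k\neq\emptyset)\sim\frac{\NN(\text{height}\ge1)}{V\chi}=\frac{2Y_1}{Vk}.
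\]
This is (i), since $\frac47-\frac3{14}=\frac5{14}$.

It also shows that, given $X_k\ne\emptyset$, the rescaled cluster converges to $\NN(\cdot\mid\text{height}\ge1)$. Take the image of the mass measure under (distance to the root, position). The limit has no atoms in the time coordinate, so (ii) follows. The scales are $M=Vk^2/Y_1^2$ and $\xi=(k/(Y_1Z))^{1/2}$. They are asymptotic to constant multiples of $k^2(\log k)^{-1/7}$ and $k^{1/2}(\log k)^{1/12}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:walk}]
The walk $S$ is the Markov process associated with $\dd_2$ and counting measure. Dividing the metric and the measure by constants divides time by their product. Apply Croydon's Theorem and Theorem~\ref{thm:tree}.
\end{proof}

\section{Appendix: Proofs of Lemmas \ref{lem:kernel}--\ref{lem:two}}

\subsection{Proofs of Lemmas \ref{lem:kernel} and \ref{lem:near}}
If $|y|\le|x|$, then $\ip{x+y}\le2\ip x$ and $\sqrt{|x+y|}\le\sqrt{|x|}+\frac12\sqrt{|y|}$. This gives \eqref{eq:3G}. The other bounds follow by comparing sums with $n$ times integrals over $\mathbb R^6$. Two kernels $|x|^{-4}$ convolve to a multiple of $|x|^{-2}$, and a third convolution diverges logarithmically.

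For Lemma~\ref{lem:near}, we have $\Gb\le\eps^{-C}\ip x^{-4}\exp(-a\sqrt{|x|/\xi})$. Part of the exponential factors gives decay in the diameter of the set of all vertices. Apply H\"older's inequality with exponents $5$ and $5/4$. With this decay, the number of permitted positions is at most $\eps^{-C}\xi^{6i}(R/\xi)^6$.

In the other factor each line carries $\ip x^{-5}$, which is locally summable. Bound this by $(\ell/j)^{-5}$ on all lines of length at least $\ell/j$. The remaining lines form trees with at most one pinned vertex each, and these can be summed from the leaves inward. The result is at most $\eps^{-C}(\xi/\ell)^{5j}\xi^{6i-5j}$. Combining the two factors gives the lemma. \qed

\subsection{Proofs of Lemmas \ref{lem:tame} and \ref{lem:hell}}
The tree-graph inequality gives exponential tails for $|K_s|$ on the scale $\chi_s^2$ \cite{AN}. The diameter is controlled by summing (H1). Let $l(0,x)$ be the length of the longest open self-avoiding path from $0$ to $x$. By BK, $\sum_x\EE[\binom{l(0,x)}j;0\lr x]\le\chi_s^{j+1}$. This gives an exponential tail on the scale $\chi_s$, and also the second bound in \eqref{eq:Ycrude}. Since $\chi\le e^{1/\eps}$, polynomial factors are harmless. Wildness is increasing, so the bounds pass to subgraphs.

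The squared Hellinger distance $\sum(\sqrt P-\sqrt Q)^2$ is at most the relative entropy. By the chain rule, the latter is the expected number of edges revealed at time $r$, multiplied by the relative entropy of one edge. These two quantities are at most $2\Omega\,\EE[|K_r|\wedge v]$ and $C(t'-r)^2/\Omega$. This proves the first claim; the case $v=\infty$ follows by a limit.

In particular, $\PP(|K_t|\ge j)\le2\PP(|K_r|\ge j)+C(t-r)^2\chi_r$. Summing gives
\[
 \EE[|K_t|\wedge v]\le C(1+v(t-r)^2)\chi_r .
\]
If $v\le M_t$, choose $r\in[t_0,t]$ with $M_r=v$. By (H2), $t-r\le C/(\lambda_r\chi_r)$, so $v(t-r)^2\le C$, and $\chi_r\le C\sqrt{v/V_t}$. If $v>M_t$, use the bound $\chi_t$. \qed

\subsection{Proof of Lemma \ref{lem:start}}
The kernel $J$ has bounded range and $J\le C/n$. On characters that are trivial on $\mathbb Z/N\mathbb Z$, we have $|\hat J(\vartheta)|\le1-(1\wedge|\vartheta|^2)/C$ for $\vartheta\in[-\pi L,\pi L]^6$. On the others, $|\hat J|=1/\Omega$. So the usual Gaussian upper bound and local central limit theorem hold for $J^{*j}$, uniformly in $N$ and $L$. For $t\le t_0$,
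\[
 \tau\le\sum_jt^jJ^{*j}\le\one_{x=0}+Cn^{-1}\ip x^{-4}\exp(-|x|n^{-1/4}/C).
\]
Use this bound up to $t_0$ and (H1) afterward. The first inequality in \eqref{eq:crude} and the tree-graph inequality give
\[
 0\le\tau*J*\tau-\dot\tau\le\tau*H*\tau,\qquad H=\tau\cdot(\tau*J*\tau).
\]
Here $H\le Cn^{-1}\one_{x=0}+Cn^{-2}\ip x^{-6}$, with the decay of the majorant. Thus $\sum H\le C\theta_1/n$ and $H*\Gb\le C\theta_1n^{-1}\Gb$. This gives the two displayed estimates of the lemma.

In the same way, $\partial_t\EE|K|^2=3\chi\EE|K|^2+O(\chi^4\theta_1/n)$. Since $V=1$ at time $0$, we get $V=1+O(\theta_1^2/n)$. Taking second moments gives
\[
 \partial_t(1/Z)=\varsigma+O\bigl((\chi+n^{1/2})\theta_1/n\bigr).
\]
Since $1/Z=0$ at time $0$, and $t=1+O(n^{-1/2})$ in the range considered, $\varsigma Z=1+O(n^{-2/5})$. In particular $\xi_{t_0}\asymp n^{1/4}$, and $\mathrm H(t_0)$ follows. \qed

\subsection{Proof of Lemma \ref{lem:two}}\label{ssec:two}
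Put $\pp=\tau/\chi$ and $\qq=G/\chi$, and use $\theta$ as time. For $|x|<\eps\xi$ we use $\dot\tau\le\tau*J*\tau$. With \eqref{eq:ode}, this gives
\[
 \partial_\theta\pp=\pp*\rho*\pp-\pp+\mathsf r,\qquad\sum_x(1+|x|^2/\xi^2)|\mathsf r(x)|\le C\eps^{1/4}.
\]
The range of $\rho$ is at most $C\eps^{1/4}\xi$, so $\partial_\theta\log\xi^2=1+O(\eps^{1/4})$. By Riemann summation, $\qq$ satisfies the same equation with an error of $\ell^1$ norm at most $\eps^c$. The exponents $c$ in this proof are absolute.

While $\chi\le n^{3/4}$, Lemma~\ref{lem:start} gives $(1-t)\chi=1+O(n^{-1/5})$. So $\tau$ is close in $\ell^1$ to its upper bound $\sum t^jJ^{*j}$, and the local central limit theorem gives $\|\pp-\qq\|_1\le\eps^c$.

\medskip\noindent\textbf{Step 1. Low frequencies.} Let $\chi\ge n^{3/4}$, and put $\tilde\qq(\vartheta)=(1+\xi^2|\vartheta|^2)^{-1}$ and $w=\hat\pp-\tilde\qq$. Then
\[
 |\partial_\theta w-(\hat\pp+\tilde\qq-1)w|\le C\eps^{1/4}(1+\xi|\vartheta|)^2 .
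\]
The coefficient has real part at most one. At every time, $|w|\le C\xi^4|\vartheta|^4$, by (H1) and the definition of $\xi$. Integrating over an interval of length $\frac1{10}\log(1/\eps)$ gives $|w|\le C\eps^{1/10}(1+\xi|\vartheta|)^4$.

\medskip\noindent\textbf{Step 2. The $\ell^1$ norm.} The function $\qq$ is within $\eps^c$ in $\ell^1$ of its smoothing to frequencies $|\vartheta|\le\eps^{-c'}/\xi$. For small $c'$, Step~1, Fourier inversion and the tail bound (H1) give $\|\qq*(\pp-\qq)\|_1\le\eps^c$. Now
\[
 \pp*\pp-\qq*\qq=2\qq*(\pp-\qq)+(\pp-\qq)^{*2}.
\]
So $y=\|\pp-\qq\|_1$ satisfies $y'\le-y+y^2+\eps^c$, in the integral sense. It is initially at most $\eps^c$, and hence remains at most $C\eps^c$.

\medskip\noindent\textbf{Step 3. Pointwise estimates.} For $x\ne0$ put $u=\ip x/\xi$, and write $\partial_\theta\tau(x)=Zn^{-1}\ip x^{-4}f_\theta(x)$. By \eqref{eq:ode} and \eqref{eq:conv}, together with $\dot\tau\le\tau*J*\tau$ when $u<\eps$,
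\begin{equation}\label{eq:f}
 |f_\theta|\le C(1\wedge u)e^{-\sqrt u}.
\end{equation}
In $\pp*\rho*\pp(x)$, one of the two factors $\pp$ is evaluated at distance at least $|x|/3$. So for $u\ge\eps^{c'}$, Step~2 and (H1) allow us to replace the convolution by $\qq*\qq$. Combined with \eqref{eq:f} for smaller $u$, this gives, for all $x\ne0$,
\[
 |f_\theta-f(u)|\le\eps^c,\qquad f(u)=u^4(\mathcal G*\mathcal G)(u)=-\tfrac12u\,\frac d{du}\bigl(u^4\mathcal G(u)\bigr).
\]
The last identity is the derivative of the resolvent with respect to its parameter.

For large $n$, the two bounds imply $f_\theta\le C_0u^{1/4}e^{-\sqrt u}$ with $C_0$ absolute. Integrate from $t_0$, using $d\theta=-2(1+O(\eps^{1/4}))\,du/u$ and the random walk bound at $t_0$. This proves the first assertion. If $\theta\ge\theta_1/8$ and $|x|\ge\frac12\xi e^{-W^2}$, then by \eqref{eq:f} we may ignore the times before $\theta-3W^2$. On the remaining interval, $Z$ is constant up to a factor $1+O(W^2\eps^{1/3})$. Integrating $f$ then gives $|\tau-G|\le\eps^cZn^{-1}|x|^{-4}$. Take $\kappa=c/2$. \qed

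\end{document}
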